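\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\miss}{\overline\Delta}

\begin{document}
\title{Packing graphs of large degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any graph on $k$ vertices. We prove that $K_n$ decomposes into copies of $F$ whenever the necessary divisibility conditions hold and $n\ge\exp(C\log^3k)$, where $C$ is an absolute constant. Thus the threshold in Wilson's graph decomposition theorem is at most quasi-polynomial. We also obtain near-perfect packings of arbitrary dense graphs on up to $n^c$ vertices. Both results allow degeneracy far above the logarithmic limit of random greedy packing. The proofs draw $F$ in a finite affine plane and tile the set of directions.
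\end{abstract}
\maketitle

\section{Introduction}

A family of graphs \emph{packs} into a graph $H$ if $H$ contains pairwise edge-disjoint copies of its members. The packing is \emph{perfect} if it uses every edge, and a perfect packing with copies of one graph $F$ is an \emph{$F$-decomposition}. Write $\gcd(F)$ for the greatest common divisor of the degrees of $F$. A graph $H$ with an $F$-decomposition must be \emph{$F$-divisible}: $e(F)$ divides $e(H)$, and $\gcd(F)$ divides every degree of $H$. The basic existence theorem of the subject is the following converse.

\begin{thm}[Wilson~\cite{Wil76}]\label{thm:wilson}
For each graph $F$ with at least one edge there is $n_0(F)$ such that, for $n\ge n_0(F)$, the graph $K_n$ has an $F$-decomposition if it is $F$-divisible.
\end{thm}

This has been extended to hosts of large minimum degree~\cite{BKLO,DP} and to hypergraphs~\cite{Kee1,GKLO}. In these results $F$ is fixed or grows extremely slowly. The best general explicit bound that we know of is due to Keevash~\cite{Kee2}. It is stated for cliques and gives $n_0(K_k)\le\exp(O(k^7\log k))$.

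A second line of work allows the packed graphs to be large, provided they are sparse. Kim, K\"uhn, Osthus and Tyomkyn~\cite{KKOT} found near-perfect packings of arbitrary bounded degree graphs. Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} did the same for graphs of bounded degeneracy and maximum degree $O(n/\log n)$. Their algorithm underlies the perfect packing results of~\cite{ABCT,ABCHPT}.

Both lines meet the same obstacle. A method that keeps the unused edges quasirandom works equally well in $\mathbb G(n,\frac12)$, which typically contains no graph of degeneracy much above $\log n$. The authors of~\cite{ABHP} point this out and ask whether near-perfect packings exist beyond that range. They also note that the existence of perfect packings with cliques of superlogarithmic order is unknown, and suggest that divisibility may often be insufficient there. Our main result shows that divisibility suffices far beyond the logarithmic range, for every graph.

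\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for each graph $F$ with $k$ vertices and at least one edge. If $n\ge\exp(C\log^3k)$ and $K_n$ is $F$-divisible, then $K_n$ has an $F$-decomposition.
\end{thm}

So $F$ may be any graph on up to $\exp\big(c(\log n)^{1/3}\big)$ vertices. When $F$ has positive density the exponent $3$ improves to $2$, and $K_n$ may be replaced by any nearly complete graph; see Theorem~\ref{thm:tech}. For near-perfect packings we can take larger graphs, and many different ones.

\begin{thm}\label{thm:near}
For each $\gamma>0$ there are $c>0$ and $n_0$ such that the following holds for $n>n_0$. Let $\mathcal G$ be a family of graphs with at most $n^{2-\gamma}$ isomorphism types and at most $(1-\gamma)\binom n2$ edges in total. Suppose that each $G\in\mathcal G$ satisfies
\[
v(G)\le\exp\big(c\sqrt{\log n}\big),\qquad\text{or}\qquad v(G)\le n^c\ \text{ and }\ e(G)\ge\gamma\, v(G)^2 .
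\]
Then $\mathcal G$ packs into $K_n$.
\end{thm}

The restriction on the number of types cannot be dropped: suitably many independent random graphs of order $25\log n$ already fail to pack (Proposition~\ref{prop:types}). Our graphs are far from spanning, so these theorems complement that of~\cite{ABHP} and do not contain it.

\subsection*{Proof outline and organisation of the paper}
Draw $F$ in a finite affine plane so that its edges have distinct directions. The images of the drawing under dilations and translations then decompose the graph of all pairs with one of these directions. This is a form of Wilson's difference method~\cite{Wil72}, with the multiplicative group of a subfield as the set of multipliers. It turns the packing problem into the problem of partitioning the directions into \emph{tiles}, the direction sets of drawings. The gain is that an uncovered direction is a union of large cliques, so the uncovered part keeps its structure.

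The directions form a cyclic group, in which drawings on a conic give tiles $\{s_x+s_y:xy\in E(F)\}$. We place such tiles on subcubes of a large cube. The subcubes overlap little, like the sets in the designs of Nisan and Wigderson~\cite{NW}, and this lets us cover a constant proportion of the group however sparse $F$ is. Taking products reduces the uncovered proportion geometrically, which gives Theorem~\ref{thm:near}. An absorbing argument then makes the tiling exact. Tiling in a product, with one factor repairing the defects left in another, is an idea of Gruslys, Leader and Tan~\cite{GLT}.

The outcome is an $F$-decomposition of one complete graph $K_r$, with $r$ a prime power. To reach all $n$ we need a polynomial bound for decompositions into such cliques. We prove this by modifying the lines of an affine space locally. Algebraic templates go back to Keevash~\cite{Kee1}, and our absorbers follow the transformer method of Barber, K\"uhn, Lo and Osthus~\cite{BKLO}. Completion by small trades is familiar from Latin squares; see~\cite{Bar}.

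Section~\ref{sec:prelim} collects tools, and Section~\ref{sec:reduce} reduces Theorem~\ref{thm:main} to two statements. The first is proved in Sections~\ref{sec:tile} and~\ref{sec:exact}, together with Theorem~\ref{thm:near}, and the second in Sections~\ref{sec:cliques} and~\ref{sec:affine}. Section~\ref{sec:concl} contains concluding remarks.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $F$ has $k$ vertices and $e\ge1$ edges, and
\[
\lambda=\lambda(F)=\min\{\log k,\ k^2/e\}.
\]
Logarithms are natural. Constants in $O(\cdot)$ are absolute, and `large' means larger than an absolute constant. We write $\miss(H)$ for the maximum degree of the complement of $H$, and $xY$ for the star with centre $x$ and leaf set $Y$.

\subsection{Quoted results}
For large $x$ there is a prime in $[x,x+x^{2/3}]$ (Ingham~\cite{Ing}), and there are at least $x/(3\log x)$ primes in $[x,2x]$. Each reduced residue class modulo $m\ge2$ contains a prime of size at most $m^{O(1)}$ (Linnik~\cite{Lin}). If $s$ divides $m$, then each $m$-vertex graph of minimum degree at least $(1-1/s)m$ has a $K_s$-factor (Hajnal and Szemer\'edi~\cite{HS}). A hypergeometric variable with $m$ draws exceeds its mean by $t$ with probability at most $\exp(-2t^2/m)$ (Hoeffding~\cite{Hoe}).

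\subsection{Moving a star}
One gadget serves for both of our absorbing arguments.

\begin{lem}\label{lem:star}
Let $F$ have a vertex of degree $d\ge1$. There is a graph $W$ with at most $2k^2$ vertices and $(4k+1)e-d$ edges, and an independent set $\{x,x'\}\cup Y$ of size $d+2$ in $W$, such that $W\cup xY$ and $W\cup x'Y$ both have $F$-decompositions. If $F=K_r$, then in $W$ the vertices $x,x'$ have degree $2r(r-1)$, those of $Y$ have degree $r-2$, and all others have degree $2(r-1)$.
\end{lem}

\begin{proof}
Let $V(F)=\{0,\dots,k-1\}$, where $0$ has degree $d$. Take vertices $z_{w,a}$ for $w\in[k-1]$ and $a\in\ZZ_{2k}$, and set
\[
D_a=\{z_{w,a}:w\in[k-1]\},\quad R_a=\{z_{w,a+w}:w\in[k-1]\},\quad R_*=\{z_{w,2w}:w\in[k-1]\}.
\]
For each $w$, replace $z_{w,2w}$ in $R_w$ by a new vertex $y_w$. The $R$-sets are now pairwise disjoint, as are the $D$-sets, and an $R$-set meets a $D$-set in at most one vertex. Put a copy of $F-0$ on each of these $4k+1$ sets, the vertex with first index $w$ playing the role of $w$. Join $x$ and $x'$ to all $z_{w,a}$ with $w\in N_F(0)$, and let $Y=\{y_w:w\in N_F(0)\}$. This defines $W$.

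To decompose $W\cup xY$, add $x$ to each $R$-set and $x'$ to each $D$-set. For $W\cup x'Y$, exchange the roles of $x$ and $x'$. The counts are immediate.
\end{proof}

\subsection{Correcting degrees}
The next proof uses a switching argument in the style of Sauer and Spencer~\cite{SS}.

\begin{lem}\label{lem:degrees}
Let $r\ge k$ be large, and let $H$ have $n\ge r^{10}$ vertices and $\miss(H)\le n/r^4$. Let $f\colon V(H)\to\gcd(F)\ZZ$ and $m\in\ZZ$ satisfy $\sum_vf(v)\equiv2em\pmod{r-1}$. Then for some $t\equiv m\pmod{\binom r2}$ there are $t$ edge-disjoint copies of $F$ in $H$ whose union $J$ satisfies $\Delta(J)\le3r^3$ and $\deg_J(v)\equiv f(v)\pmod{r-1}$ for all $v$.
\end{lem}

\begin{proof}
Choose $t\equiv m\pmod{\binom r2}$ with $rn\le t<rn+r^2$, and fix a vertex $v_0$. For each $v\ne v_0$ choose integers $0\le a_w(v)<r-1$, for $w\in V(F)$, with
\begin{equation}\label{eq:cong}
\sum_wa_w(v)\deg_F(w)\equiv f(v)\pmod{r-1}.
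\end{equation}
Choose $0\le a_w(v_0)<r-1$ so that $\sum_va_w(v)\equiv t\pmod{r-1}$. Adding $r-1$ at most twice to each $a_w(v)$, we can arrange that $\sum_va_w(v)=t$ for each $w$. Summing over all vertices shows that~\eqref{eq:cong} holds for $v_0$ too.

Consider the arrays with $t$ rows and columns indexed by $V(F)$ in which $v$ occurs $a_w(v)$ times in column $w$. Each vertex occurs at most $3r^2$ times. It suffices to find such an array whose rows are edge-disjoint $k$-cliques of $H$, since we can then put a copy of $F$ on each row.

In a given array, call two vertices \emph{close} if they are equal, are non-adjacent in $H$, or share a row. Each vertex is close to at most $\Lambda=n/r^4+1+3r^3$ vertices. Let $x$ be an entry of a row $R$. Since $3r^2(k+1)\Lambda<t$, there is a row $R'$ with no entry close to $x$, whose entry $y$ in the column of $x$ is close to no entry of $R$.

Swapping $x$ and $y$ removes every repetition within $R$ that involves the cell of $x$, and creates no repetition. Hence some array has no repeated entry in any row. Among these, choose one with the fewest pairs of cells in a row whose entries are non-adjacent or also share another row. If $x$ belongs to such a pair, then the swap destroys that pair and creates none. So there is no such pair.
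\end{proof}

\section{Reducing the main theorem}\label{sec:reduce}

We prove Theorem~\ref{thm:main} in the following stronger form. Recall that $\lambda\le\log k$.

\begin{thm}[Main technical result]\label{thm:tech}
There is an absolute constant $C$ such that the following holds with $T=\exp(C\lambda\log^2k)$. Every $F$-divisible graph $H$ on $n\ge T$ vertices with $\miss(H)\le n/T$ has an $F$-decomposition.
\end{thm}

This follows from two results. The first provides a single decomposition.

\begin{thm}\label{thm:base}
Let $K\ge k$ be large. There is an odd prime power $r$ with $K\le r\le\exp\big(O(\lambda\log^2K)\big)$ such that $K_r$ has an $F$-decomposition.
\end{thm}

The second lets us pass from $K_r$ to all larger hosts at polynomial cost.

\begin{thm}\label{thm:cliques}
Let $r$ be a large odd prime power. Every $K_r$-divisible graph $H$ on $n\ge r^{700}$ vertices with $\miss(H)\le r^{-34}n$ has a $K_r$-decomposition.
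\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $K$ be the maximum of $k$ and a large constant, so that $\log K=O(\log k)$. Take $r$ from Theorem~\ref{thm:base}. For large $C$ we have $T\ge r^{700}$. Apply Lemma~\ref{lem:degrees} with $f=\deg_H$ and $m=e(H)/e$, and remove the resulting copies of $F$. What remains is $K_r$-divisible, and its complement has maximum degree at most $n/T+3r^3\le r^{-34}n$. Decompose it into copies of $K_r$ by Theorem~\ref{thm:cliques}, and decompose each of these into copies of $F$.
\end{proof}

\section{Tiling the directions}\label{sec:tile}

\subsection{Tiles}
Let $Q$ be an odd prime power, and regard $\FF_{Q^2}$ as a plane over $\FF_Q$. Its set of directions is
\[
\Omega_Q=\FF_{Q^2}^*/\FF_Q^*,
\]
a cyclic group of order $Q+1$, which we write additively. A \emph{drawing} of a graph is an injection of its vertices into the plane under which its edges have pairwise distinct directions. A \emph{tile} is the set of edge directions of a drawing of $F$. A set is \emph{tileable} if it is a disjoint union of tiles. Thus any drawing of a graph with an $F$-decomposition has a tileable set of edge directions. Multiplying a drawing by an element of $\FF_{Q^2}^*$ shows that translates of tiles are tiles.

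\begin{lem}\label{lem:homothety}
If $S\subseteq\Omega_Q$ is tileable, then the graph on $\FF_{Q^2}$ formed by the pairs with direction in $S$ has an $F$-decomposition.
\end{lem}

\begin{proof}
We may assume that $S$ is the tile of a drawing $\phi$. Let $I\subseteq\FF_Q^*$ contain exactly one element of each pair $\{a,-a\}$. Take the copies of $F$ given by $a\phi+b$, for $a\in I$ and $b\in\FF_{Q^2}$. A pair $\{u,v\}$ with direction in $S$ is parallel to exactly one edge $xy$ of the drawing. For exactly one ordering of $u,v$ we have $u-v=a(\phi(x)-\phi(y))$ with $a\in I$, and then $b$ is determined. So the pair lies in exactly one copy.
\end{proof}

A \emph{sum tile} in an abelian group is a set $\{s_x+s_y+t:xy\in E(F)\}$, where the labels $s_x$ are distinct and the $e$ sums are distinct. The next lemma is the classical group law for the chords of a conic.

\begin{lem}\label{lem:conic}
Every sum tile in $\Omega_Q$ is a tile.
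\end{lem}

\begin{proof}
The map $z\mapsto z^{Q-1}$ induces an isomorphism from $\Omega_Q$ to the group $\{\theta:\theta^{Q+1}=1\}$. Draw $x$ at the element $\theta_x$ corresponding to $-s_x$. Since $\theta_x^Q=\theta_x^{-1}$, we have
\[
(\theta_x-\theta_y)^{Q-1}=-(\theta_x\theta_y)^{-1}.
\]
Hence $xy$ has direction $s_x+s_y+t_0$, where $t_0$ corresponds to $-1$. Now translate.
\end{proof}

\subsection{Covering almost everything}

\begin{lem}\label{lem:near}
There is an absolute constant $C_0$ such that the following holds. If $0<\eps<\frac12$ and $\log M\ge C_0\lambda\log k\log(1/\eps)$, then $\ZZ_M$ contains disjoint sum tiles covering all but at most $\eps M$ elements.
\end{lem}

\begin{proof}
We first work in $\ZZ$. We give two ways to find an integer $P$ and a set $D\subseteq[0,P)$ of size at least $\rho P$ that is a disjoint union of sum tiles with labels in $[0,P)$.

Let $p\in[k,2k]$ be an odd prime. The integers $s_i=2pi+(i^2\bmod p)$, for $0\le i<k$, are less than $8k^2$ and have distinct pairwise sums~\cite{ET}. Using them as labels gives the first construction, with $P=16k^2$ and $\rho=e/(16k^2)$.

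For the second, write the $s_i$ in binary as vectors in $\{0,1\}^a$, where $a=\lceil\log_2(8k^2)\rceil$. These vectors also have distinct pairwise sums, so they give a sum tile $S\subseteq\{0,1,2\}^a$ of density $\delta=e/3^a$. Put $b=3a^2$ and $P=3^b$. Identify $[0,P)$ with $\{0,1,2\}^b$ by ternary expansion, and split the coordinates into $a$ groups of size $3a$.

Let $B$ contain one coordinate from each group. The points whose restriction to $B$ lies in $S$ form a union of $3^{b-a}$ disjoint sum tiles, one for each choice of the coordinates outside $B$. Call these the \emph{$B$-tiles}. If a $B$-tile meets a $B'$-tile, then its coordinates in $B'\setminus B$ agree with those of some element of $S$. So the proportion of $B$-tiles that meet some $B'$-tile is at most
\[
e/3^{a-|B\cap B'|}=\delta\,3^{|B\cap B'|}.
\]
Choose $B_1,\dots,B_m$ independently and uniformly, where $m=\lceil1/(4\delta)\rceil$. For $i\neq j$ we have
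\[
\mathbb E\,3^{|B_i\cap B_j|}=\Big(1+\frac2{3a}\Big)^a<2 .
\]
Discard each $B_i$-tile that meets a $B_j$-tile with $j<i$. For each $i$, the expected proportion discarded is at most $2\delta(m-1)\le\frac12$. The remaining tiles are disjoint, and for some choice they cover at least $m\delta P/2\ge P/8$ points. This gives the second construction, with $\log P=O(\log^2k)$ and $\rho=\frac18$.

In the better of the two constructions, $\rho^{-1}\log P=O(\lambda\log k)$. Let $j=\lceil\rho^{-1}\log(2/\eps)\rceil$, and consider the integers in $[0,P^j)$ having at least one base-$P$ digit in $D$. Group them by the position of the first such digit and the values of all other digits. Each group is a translate of $P^iD$ for some $i$, and so is a disjoint union of sum tiles. At most $(1-\rho)^jP^j\le\eps P^j/2$ integers are left over. For large $C_0$ we have $M\ge2P^j/\eps$, and we finish by placing $\lfloor M/P^j\rfloor$ consecutive translates of this configuration in $\ZZ_M$.
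\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
We may assume $\gamma<1$ and ignore edgeless graphs. Choose a prime $Q\in[n^{\gamma/6},2n^{\gamma/6}]$ and put $m=Q^2$. If $c$ is small enough, each $G\in\mathcal G$ satisfies the hypothesis of Lemma~\ref{lem:near} with $M=Q+1$ and $\eps=\gamma/4$. By Lemmas~\ref{lem:homothety} and~\ref{lem:conic}, edge-disjoint copies of $G$ then cover at least $(1-\gamma/4)\binom m2$ edges of $K_m$.

Choose a prime $p=(1-o(1))n/m$ with $p\le n/m$; note that $p>m$. The sets $\{(i,a+ib):i\in[m]\}$, for $a,b\in\FF_p$, are $p^2$ edge-disjoint copies of $K_m$ on $[m]\times\FF_p$. So $K_n$ contains edge-disjoint copies of $K_m$ covering all but $o(n^2)$ edges. Fill them one at a time, each with graphs of a single isomorphism type. At most one clique per type is left partly filled, which wastes at most $n^{2-\gamma}m^2=o(n^2)$ edges. As $1-\gamma<1-\gamma/4$, we do not run out of cliques.
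\end{proof}

\section{Completing the tiling}\label{sec:exact}

In this section $K\ge k$ is large and $q\ge K^{50}$ is a prime. We construct a subset of $\Omega_q$ that can absorb any few further directions, and then deduce Theorem~\ref{thm:base}. The first step lets us use an arbitrary set of $e$ directions as if it were a tile.

\begin{lem}\label{lem:eset}
Let $E\subseteq X\subseteq\Omega_q$, with $|E|=e$ and $|X|\le q/K^4$. There is $A_E\subseteq\Omega_q\setminus X$ with $|A_E|\le2K^5$ such that $A_E$ and $A_E\cup E$ are tileable.
\end{lem}

\begin{proof}
Call a direction \emph{fresh} if it is outside $X$ and has not yet been used. At all times at most $q/K^3$ directions will fail to be fresh.

Let $J$ have at most $2K^2$ vertices and $5K^3$ edges. Any injective placement of an independent set of $J$ extends to a drawing of $J$ with fresh directions. Indeed, place the other vertices one at a time. Each must avoid the earlier points, the lines through two earlier points, and the lines through an earlier point in a direction that is not fresh. These are fewer than $q/2$ lines, so a choice is available.

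Next, given distinct directions $\alpha,\beta$ that are not fresh, we find a set $B$ of $(4k+1)e-1$ fresh directions such that $B\cup\{\alpha\}$ and $B\cup\{\beta\}$ are tileable. Take $W,x,x'$ and $Y=\{y_1,\dots,y_d\}$ from Lemma~\ref{lem:star}. Put $\sigma_0=\alpha$ and $\sigma_d=\beta$, and choose distinct fresh directions $\sigma_1,\dots,\sigma_{d-1}$. Place $x$ and $x'$ on a line whose direction is none of the $\sigma_i$. Place $y_i$ where the line through $x$ of direction $\sigma_{i-1}$ meets the line through $x'$ of direction $\sigma_i$. These $d+2$ points are distinct. Extend the placement to a drawing of $W$ with fresh directions, and let $B$ consist of these directions and $\sigma_1,\dots,\sigma_{d-1}$. Then $W\cup xY$ has direction set $B\cup\{\alpha\}$, and $W\cup x'Y$ has direction set $B\cup\{\beta\}$. Both sets are therefore tileable.

Finally, write $E=\{\alpha_1,\dots,\alpha_e\}$ and choose a tile $\{\beta_1,\dots,\beta_e\}$ of fresh directions. Construct a set $B_i$ for each pair $\alpha_i,\beta_i$ in turn, and let $A_E=\bigcup_i(B_i\cup\{\beta_i\})$. This set is tileable. So is $A_E\cup E$, using the sets $B_i\cup\{\alpha_i\}$ and the tile $\{\beta_1,\dots,\beta_e\}$.
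\end{proof}

We cannot afford a separate gadget for every direction. Instead we first move the directions to be absorbed into a set of size about $\sqrt q$.

\begin{lem}\label{lem:row}
There is $A\subseteq\Omega_q$ such that $A\cup L$ is tileable whenever $L\subseteq\Omega_q\setminus A$, $|L|\le K^3$ and $e$ divides $|L|$.
\end{lem}

\begin{proof}
Identify $\Omega_q$ with $\ZZ_{q+1}$. Let $m=\lceil\sqrt{q+1}\,\rceil$ and
\[
S=\{0,1,\dots,2m\}\cup\{-m,0,m,\dots,(m-1)m\}.
\]
Every element is a sum of two distinct elements of $S$. Indeed, it can be written as $i+jm=(i+m)+(j-1)m$ with $0\le i,j<m$, and these two representations cannot both have equal summands. Fix a set $U$ of $K^6$ elements. Choose $Z\supseteq(S\cup U)+U$ such that $e$ divides $|Z|$ and $K^8\le|Z|\le6K^6\sqrt q$.

Put $g=K^3e^2$, and choose pairwise disjoint $(e-1)$-sets $B_1,\dots,B_g$ outside $Z$. Fix a partition of $Z$ into $e$-sets. Let $\mathcal E$ consist of its parts and all sets $B_i\cup\{z\}$ with $z\in Z$. Apply Lemma~\ref{lem:eset} to the members $E$ of $\mathcal E$ in turn, keeping the sets $A_E$ disjoint from one another and from $Z\cup\bigcup_iB_i$. This is possible because altogether we use at most $K^{19}\sqrt q\le q/K^4$ directions. Set
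\[
A=Z\cup\bigcup_iB_i\cup\bigcup_{E\in\mathcal E}A_E .
\]

Now let $L$ be given, and fix an edge $xy$ of $F$. For each $c\in L$ in turn we construct a sum tile containing $c$. Choose distinct $s_x,s_y\in S$ with $s_x+s_y=c$. Choose the other labels one at a time from $U$, keeping the labels distinct and avoiding all sums used so far. At most $K+K\cdot K^3e<K^6$ values are excluded at each step. We obtain disjoint tiles whose union is $L\cup Z'$, where $Z'\subseteq Z$ and $|Z'|=(e-1)|L|$.

The set $Z'$ meets at most $K^3e=g/e$ parts of $Z$, and $e$ divides $|Z'|$. So some union of parts contains $Z'$ and has size exactly $|Z'|+g$. Match its $g$ elements outside $Z'$ to $B_1,\dots,B_g$. Together with the remaining parts, this partitions $(Z\setminus Z')\cup\bigcup_iB_i$ into members of $\mathcal E$. Tile $A_E\cup E$ for these members, and $A_E$ for all the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
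By Linnik's theorem there is a prime $q\equiv-1\pmod{2eK^{50}}$ with $q\le K^{O(1)}$. Let $x=C_1\lambda\log K$, for a large constant $C_1$. At most $\log(q+1)/\log x$ primes in $[x,2x]$ divide $q+1$, so some prime $d\in[x,2x]$ does not. Note that $d$ is odd and $d\le K$. Put
\[
Q=q^d,\qquad M=\frac{Q+1}{q+1}=\sum_{i=0}^{d-1}(-q)^i .
\]
Then $q^{d-2}\le M\le q^{d-1}$. Moreover $M\equiv d\pmod{q+1}$, so $M$ is coprime to $q+1$.

As $d$ is odd, $\FF_{q^2}\cap\FF_Q=\FF_q$. Hence the inclusion $\FF_{q^2}\subseteq\FF_{Q^2}$ identifies $\Omega_q$ with the subgroup of $\Omega_Q$ of order $q+1$, and tiles of $\Omega_q$ are tiles of $\Omega_Q$. We may thus write
\[
\Omega_Q=\Omega_q\times\ZZ_M .
\]
Call the sets $\Omega_q\times\{y\}$ \emph{rows} and the sets $\{c\}\times\ZZ_M$ \emph{columns}. By translation, tiles of $\Omega_q$ can be used in any row. By Lemma~\ref{lem:conic}, sum tiles of $\ZZ_M$ can be used in any column.

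For large $C_1$, Lemma~\ref{lem:near} gives $R\subseteq\ZZ_M$ with $|R|\le q^{-2}M$ whose complement is a disjoint union of sum tiles. Take $A$ from Lemma~\ref{lem:row}. Both $|A|$ and $q+1$ are divisible by $e$, so we can partition $\Omega_q\setminus A$ into $e$-sets $E_1,\dots,E_s$. Choose $t_1,\dots,t_s\in\ZZ_M$ independently and uniformly. In each column indexed by an element of $E_i$, tile the complement of $R+t_i$.

A given $y\in\ZZ_M$ lies in at least $d$ of the sets $R+t_i$ with probability at most $\big((q+1)q^{-2}\big)^d<1/M$. So we can choose the $t_i$ such that this happens for no $y$. The untiled part of each row is then the union of $A$ and fewer than $d$ of the sets $E_i$. Since $de\le K^3$, it is tileable by Lemma~\ref{lem:row}.

Thus $\Omega_Q$ is tileable, and $K_r$ has an $F$-decomposition for $r=Q^2$ by Lemma~\ref{lem:homothety}. Finally, $\log r=2d\log q=O(\lambda\log^2K)$.
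\end{proof}

\section{Proof of Theorem~\ref{thm:cliques}}\label{sec:cliques}

From now on $r$ is a large odd prime power. Let $N=r^d\ge r^{40}$ and $V=\FF_r^d$. The affine lines of $V$ form a $K_r$-decomposition of the complete graph on $V$. A \emph{pencil} is the set of lines through one point of $V$ or one point at infinity, called its \emph{centre}. Each line lies in $r+1$ pencils, and two pencils share at most one line. A set of lines is \emph{$\alpha$-sparse} if no pencil contains more than $\alpha N$ of them.

We need three lemmas, which are proved in Section~\ref{sec:affine}. The first builds an absorber on new vertices.

\begin{lem}\label{lem:absorber}
Let $L$ be a $K_r$-divisible graph on $V$. There is a graph $A$ on a superset of $V$, with $V$ independent in $A$, such that $A$ and $A\cup L$ have $K_r$-decompositions. Moreover $e(A)\le r^6e(L)$, each $v\in V$ has $\deg_A(v)\le r^3\deg_L(v)$, and all other vertices have degree between $2$ and $r^4$.
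\end{lem}

The second places the absorber in $V$.

\begin{lem}\label{lem:embed}
Let $\cD$ be an $r^{-28}$-sparse set of lines. Let $L$ and $A$ be as in Lemma~\ref{lem:absorber}, with $\Delta(L)\le r^{-27}N$. There is a map $\phi\colon V(A)\to V$, fixing $V$ pointwise, that sends the edges of $A$ to pairs spanning pairwise distinct lines outside $\cD$. These lines together with $\cD$ form an $r^{-12}$-sparse set.
\end{lem}

The third inserts prescribed cliques into the decomposition by lines.

\begin{lem}\label{lem:insert}
Let $\cP$ be a set of $r$-cliques on $V$ whose edges span pairwise distinct lines, none of which lies in a given set $\cD$ of lines. Suppose that these lines together with $\cD$ form an $r^{-12}$-sparse set. Then some $K_r$-decomposition of the complete graph on $V$ contains $\cD\cup\cP$.
\end{lem}

These lemmas deal with hosts whose order is just above a power of $r$.

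\begin{lem}\label{lem:power}
If $H$ is $K_r$-divisible, $N\le v(H)\le(1+r^{-32})N$ and $\miss(H)\le r^{-32}N$, then $H$ has a $K_r$-decomposition.
\end{lem}

\begin{proof}
Put $\eps=r^{-30}$. We first remove $v(H)-N$ vertices, one at a time. By the Hajnal--Szemer\'edi theorem, the neighbourhood of the current vertex has a $K_{r-1}$-factor. We delete the vertex and the edges of the resulting $r$-cliques. Each step increases $\miss(H)$ by less than $r$, so $\miss(H)\le\eps N$ throughout. We may therefore assume that $v(H)=N$ and $\miss(H)\le\eps N$.

Identify $V(H)$ with $V$ by a uniformly random bijection, and let $\cD$ be the set of lines containing a non-edge of $H$. The pairs on the lines of one pencil, other than those containing its centre, split into at most $r$ matchings. Put $s=\lceil11\eps N\rceil$. A given matching contains at least $s$ non-edges with probability at most
\[
\binom Ns\Big(\frac{\eps N}{N-2s}\Big)^s\le2^{-s}.
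\]
There are at most $2N$ pencils. By the union bound we can arrange that each contains at most $rs+\eps N\le r^{-28}N$ lines of $\cD$.

Let $L$ consist of the edges of $H$ lying on lines of $\cD$. Then $L$ is $K_r$-divisible and $\Delta(L)\le r^{-27}N$. Take $A$ and $\phi$ from Lemmas~\ref{lem:absorber} and~\ref{lem:embed}. The map $\phi$ is injective on the edges of $A\cup L$, so both $\phi(A)$ and $\phi(A)\cup L$ have $K_r$-decompositions. Apply Lemma~\ref{lem:insert} to a decomposition $\cP$ of $\phi(A)$. In the resulting decomposition of the complete graph, replace $\cD\cup\cP$ by a decomposition of $\phi(A)\cup L$. This decomposes $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cliques}]
We split $H$ into graphs to which Lemma~\ref{lem:power} applies. Choose a power $N$ of $r$ such that $x=n/N$ lies in $[r^{100},r^{101})$, and a prime $u\in[x-2x^{2/3},x-x^{2/3}]$. Partition $V(H)$ randomly into $u^2$ \emph{clusters} of sizes as equal as possible, and put $g=n/u^2\ge r^{498}$. By Hoeffding's inequality we may assume that each vertex has at most $2r^{-34}g$ non-neighbours in each cluster. Index the clusters by the points of $\FF_u^2$. The clusters on any line of this plane have total size within $u$ of $n/u$, and hence between $N$ and $(1+r^{-32})N$.

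We first make the number of edges between any two clusters even. Call a pair of clusters \emph{odd} if this fails for it. All degrees in $H$ are even, so each cluster lies in an even number of odd pairs. Fix a cluster $X_0$. For each odd pair $XY$ not containing $X_0$, remove an $r$-clique with one vertex in $X$, one in $Y$ and $r-2$ in $X_0$. Since $ru^4\le r^{405}$, these cliques can be chosen greedily to be vertex-disjoint. Afterwards all odd pairs contain $X_0$. As each cluster still lies in an even number of odd pairs, there are none.

For each line $\ell$ of $\FF_u^2$, let $H_\ell$ initially consist of the edges between distinct clusters of $\ell$. We distribute the edges inside clusters so that every $H_\ell$ becomes $K_r$-divisible. To do so we apply Lemma~\ref{lem:degrees}, with $F=K_2$, to the unassigned edges of a cluster. This happens at most $u+1$ times per cluster, and each application lowers degrees by at most $3r^3$, so the hypothesis on $\miss$ always holds. Fix a non-vertical line $\ell_0$.

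First let $\ell\ne\ell_0$ be non-vertical. For each cluster $X$ on $\ell$, let $c_X$ be the even number of edges between $X$ and the other clusters of $\ell$. Apply the lemma in $X$ with $f=-\deg_{H_\ell}$ and $m=-c_X/2$, and add the resulting edges to $H_\ell$. The initial number of edges of $H_\ell$ was $\sum_Xc_X/2$, so $H_\ell$ is now $K_r$-divisible.

Next let $\ell$ be vertical, and let $X$ be its cluster on $\ell_0$. Add to $H_\ell$ all unassigned edges inside the other clusters of $\ell$. The vertices of those clusters now have degree divisible by $r-1$ in $H_\ell$, because all their other edges belong to graphs already made divisible. Hence we can apply the lemma in $X$ with $f=-\deg_{H_\ell}$ and $m=-e(H_\ell)$. Adding the resulting edges makes $H_\ell$ divisible.

All remaining edges go to $H_{\ell_0}$, which is then divisible because $H$ is. Each $H_\ell$ satisfies $\miss(H_\ell)\le2r^{-34}gu+g+r\le r^{-32}N$, so Lemma~\ref{lem:power} decomposes it.
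\end{proof}

\section{Absorbing in affine space}\label{sec:affine}

\subsection{Building the absorber}

\begin{proof}[Proof of Lemma~\ref{lem:absorber}]
Start with the disjoint union of $L$ and $e(L)$ copies of $K_r$ on new vertices, which we call \emph{private cliques}. We transform this graph into a disjoint union of $r$-cliques by \emph{moves}. A move replaces a star $xY$ with $|Y|=r-1$ by a star $x'Y$, none of whose pairs has been an edge before. We regard the edges as keeping their identity while one of their ends is moved.

First split the edges at each vertex of $V$ in turn into stars of size $r-1$, and move each star to its own new centre. This turns $L$ into an $(r-1)$-regular graph $L^*$ on $2e(L)/(r-1)$ \emph{main} vertices. Their number is divisible by $r$.

Suppose that $x,x'$ have degree $r-1$, are non-adjacent and have no common neighbour. We can move both their stars to one new vertex, and then split its edges between two further new vertices. Regarding the latter as the successors of $x$ and $x'$, we can in this way interchange one edge-end at $x$ with one at $x'$. Call these four moves an \emph{exchange}. The reverse of an exchange is again an exchange. We use exchanges in four stages.

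In the first stage, assign to each edge $xy$ of $L^*$ an edge $x'y'$ of its own private clique. An exchange at $x,x'$ replaces these two edges by $xy'$ and $x'y$. After this stage the main vertices are pairwise non-adjacent and have disjoint neighbourhoods. So any exchange between two main vertices is allowed, and it preserves this property.

Let $L^0$ be a disjoint union of $r$-cliques covering the main vertices. It has $e(L)$ edges. Applying the first stage to $L^0$ would give a graph that differs from the present one only by a permutation of the edge-ends at main vertices. Every permutation is a product of two involutions. In the second and third stages we carry out these involutions, with one exchange for each transposition of ends at different vertices. In the fourth stage we undo the first stage for $L^0$. The final graph is a disjoint union of $r$-cliques.

In each stage a vertex, followed through its successors, takes part in at most $r-1$ exchanges, and an edge-end changes its vertex at most once. Hence each edge is involved in at most $2+32(r-1)\le32r$ moves. There are therefore at most $17r^2e(L)$ moves in total.

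For each move from $xY$ to $x'Y$, attach a copy of the graph $W$ from Lemma~\ref{lem:star} for $K_r$, with all vertices outside $\{x,x'\}\cup Y$ new. Let $A$ be the union of the initial private cliques, these copies of $W$, and all stars created by moves. This union is edge-disjoint, and each of its edges has an end outside $V$. Pairing each $W$ with the star its move creates gives a decomposition of $A$. On the other hand, each pair that is ever an edge of the changing graph is either deleted by exactly one move or lies in the final graph. So pairing each $W$ with the star its move deletes, and adding the final cliques, gives a decomposition of $A\cup L$.

Each move contributes $(4r+1)\binom r2$ edges to $A$, which gives $e(A)\le r^6e(L)$. At a vertex $v$ of the changing graph, it contributes at most $2r+1$ edges for each moved edge incident to $v$. The number of edges ever incident to $v$ is $\deg_L(v)$ if $v\in V$, and at most $2(r-1)$ otherwise. The degree bounds follow.
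\end{proof}

\subsection{Choosing unused lines}
The remaining two proofs are greedy. Each maintains a set $\cU$ of \emph{used} lines and, for suitable $\theta$ and $\beta$, the conditions
\begin{equation}\label{eq:inv}
|\cU|\le\beta N^2\qquad\text{and}\qquad\cU\text{ is $2\theta$-sparse}.
\end{equation}
Call a pencil \emph{heavy} if it contains at least $\theta N$ used lines. There are at most $2r\beta N/\theta$ heavy pencils. For a point $c$, possibly at infinity, call a line through $c$ \emph{bad for $c$} if it is used or lies in a heavy pencil whose centre is not $c$. If $z\in V$ is uniformly random, then
\begin{equation}\label{eq:bad}
\mathbb P\big(z\ne c\text{ and the line $cz$ is bad for }c\big)\le2r\theta+2r^2\beta/\theta .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Take $\theta=r^{-13}$ and $\beta=r^{-20}$, and start with $\cU=\cD$. We embed the vertices outside $V$ one at a time, adding to $\cU$ the line spanned by each embedded edge. Since $e(A)\le r^{-21}N^2$, the first condition of~\eqref{eq:inv} holds throughout. We choose the image $z$ of the next vertex $v$ subject to the following rules.
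\begin{enumerate}
\item The point $z$ is not the image of a neighbour of $v$, or of a vertex having a common neighbour with $v$ outside $V$.
\item It lies on no line through the images of two neighbours of $v$.
\item It is the image of fewer than $r^{-18}N$ earlier vertices outside $V$.
\item For each embedded neighbour $w$ of $v$, the line $\phi(w)z$ is not bad for $\phi(w)$.
\end{enumerate}
By rule~(1) at earlier steps, the embedded neighbours of $v$ have distinct images. Rules~(1) and~(2) exclude at most $2r^9$ points. Rule~(3) excludes at most $r^{-3}N$, since there are at most $e(A)$ vertices to embed. By~\eqref{eq:bad}, rule~(4) excludes at most $3N/r$. So $z$ exists, and the new lines are distinct and unused.

A pencil gains at most $r^4$ lines in one step. Once it is heavy, it gains a line only through an edge of $A$ with an end already embedded at its centre. There are at most $r^{-24}N+r^4(r^{-18}N+1)$ such edges. So $\cU$ remains $2\theta$-sparse, and $2\theta\le r^{-12}$.
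\end{proof}

\subsection{Inserting cliques}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
We first describe how to insert one clique $G=\{g_1,\dots,g_r\}\in\cP$. Call the lines $g_ig_j$ its \emph{anchors}. Let $Y=\{y_1,\dots,y_r\}$ be a line none of whose points lies on an anchor. Let $\Pi_i$ be the plane spanned by $g_i$ and $Y$, and for $j\ne i$ let $\Pi_{ij}$ be the plane spanned by $y_i,g_i,g_j$. Let $\cK_i$ be the set of lines through $y_i$ or $g_i$ that lie in $\Pi_i$ or in some $\Pi_{ij}$, and put $\cK=\bigcup_i\cK_i$. Call the points of $G\cup Y$ \emph{special}. Let $\pi$ be the permutation that swaps $y_i$ and $g_i$ for every $i$ and fixes all other points.

We claim that the set of pairs covered by $\cK$ is invariant under $\pi$. A line containing $y_i$ or $g_i$ and a second special point belongs to $\cK_i$. So all pairs of special points are covered. Pairs of non-special points are fixed by $\pi$. Finally, if $w$ is not special, then $y_iw$ is covered exactly when $w$ lies in $\Pi_i$ or in some $\Pi_{ij}$, and the same is true of $g_iw$. This proves the claim.

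We may therefore replace $\cK$ by $\pi(\cK)$, which contains $\pi(Y)=G$. It remains to choose $Y$ for each $G\in\cP$ so that the sets $\cK$ are disjoint from one another and from $\cD$.

Write $\FF_r=\{t_1,\dots,t_r\}$ and put $y_i=a+t_ib$, where $a,b\in V$ are independent and uniform. With probability at least $1-r^4/N$ we have $b\ne0$ and no $y_i$ lies on an anchor. In that case the lines of $\cK$ other than the anchors are given by the following list, where $i\ne j$ and $\mu\in\FF_r$:
\begin{itemize}
\item in $\Pi_{ij}$, the joins of $y_i$ to the $r+1$ points of $g_ig_j$, including its point at infinity, and the joins of $g_i$ to the points $y_i+\mu(g_j-g_i)$;
\item in $\Pi_i$, the joins of $g_i$ to $y_1,\dots,y_r$ and to $g_i+b$, the join of $y_i$ to $y_i+b$, and the joins of $y_i$ to the points $g_i+\mu b$ with $\mu\ne0$.
\end{itemize}
The list has at most $3r^3$ entries. Each entry joins a point $c$ to an independent uniform point of $V$. Here $c$ is either a fixed point of an anchor, possibly at infinity, or is itself uniform in $V$.

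Take $\theta=r^{-5}$ and $\beta=r^{-11}$. Initially let $\cU$ consist of $\cD$ and the anchors of all cliques in $\cP$. Then $|\cU|\le r^{-13}N^2$ and $|\cP|\le3r^{-15}N^2$. Process the cliques in turn. For each, choose $a,b$ in the general position above such that no listed line is bad for its point $c$, and no uniform point $c$ is the centre of a heavy pencil. By~\eqref{eq:bad}, a random choice fails with probability at most
\[
\frac{r^4}N+3r^3\Big(2r\theta+\frac{2r^2\beta}\theta+\frac{2r\beta}\theta\Big)<1 .
\]
Add the listed lines to $\cU$.

We add at most $9r^{-12}N^2$ lines in total, so $|\cU|\le\beta N^2$ throughout. A heavy pencil gains lines only when it contains an anchor of the current clique, and this happens in at most $r^{-12}N$ steps. So each pencil contains at most $\theta N+3r^3+3r^{-9}N\le2\theta N$ used lines, and~\eqref{eq:inv} is maintained. Each set $\cK$ consists of the anchors of its own clique and of previously unused lines. The sets $\cK$ are therefore disjoint from one another and from $\cD$, as required.
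\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection{The bound in Theorem~\ref{thm:main}}
We do not know whether $n_0(F)$ is bounded by a polynomial in $k$. All superpolynomial losses occur in Lemma~\ref{lem:near}. In the exponent $\log^3k$, one logarithm is the number of digits of a label. A second is the price of covering a constant proportion of the directions when $F$ is sparse. The third comes from reducing the uncovered proportion to $k^{-O(1)}$. A polynomial version of that lemma for $\eps=k^{-O(1)}$ is thus the natural next target. We have made no attempt to optimise the constants.

\subsection{Limits for general families}
A first moment calculation shows that, beyond logarithmic degeneracy, some repetition among the packed graphs is needed.

\begin{prop}\label{prop:types}
For large $n$ and $25\log n\le k\le\sqrt n$, there is a family of $k$-vertex graphs, each with at least $k^2/5$ edges and with at most $\frac45\binom n2$ edges in total, that does not pack into $K_n$.
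\end{prop}

\begin{proof}
Take $m=\big\lceil\frac32\binom n2/\binom k2\big\rceil$ independent copies of $\mathbb G(k,\frac12)$. With high probability they satisfy the bounds on the numbers of edges. Fix injections of their vertex sets into $K_n$. A pair lying in $\mu$ of the images is used at most once with probability $(\mu+1)2^{-\mu}\le(3/4)^{\mu-1}$, independently for different pairs. The values $\mu-1$ sum to at least $\frac m3\binom k2$. So a packing exists with probability at most $n^{km}(3/4)^{m\binom k2/3}=o(1)$.
\end{proof}

This argument does not apply to copies of a single graph. It would be interesting to know how large the order of an arbitrary graph of superlogarithmic degeneracy can be if its copies are to pack $K_n$ almost perfectly. In particular, our method says nothing about spanning graphs.

\end{document}
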